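\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\A{\mathbb A}\def\D{\mathbb D}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cR{\mathcal R}
\def\cZ{\mathcal Z}\def\cJ{\mathcal J}\def\cV{\mathcal V}\def\cS{\mathcal S}
\def\bF{\mathbf F}\def\bM{\mathbf M}\def\sS{\mathsf S}
\def\Diff{\mathrm{Diff}}\def\Per{\mathrm{Per}}\def\Card{\mathrm{Card}\,}\def\id{\mathrm{id}}
\def\run{\mathsf{run}}\def\rew{\mathsf{rew}}\def\out{\mathsf{out}}\def\back{\mathsf{back}}
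\def\bl{\square}
\def\qand{\quad\text{and}\quad}

\begin{document}

\title[Fast growth in generic families of surface diffeomorphisms]{Generic families of surface diffeomorphisms with a fast growth of the number of periodic points at every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed surface we construct an open set of diffeomorphisms in which a generic $C^\infty$-family, with any number of parameters, has the following property. At every parameter, the number of isolated $n$-periodic points exceeds a prescribed sequence for infinitely many $n$. The same holds in class $C^r$ for all large $r$.

Hence Arnold's problem on the typical growth of the number of periodic points has a negative answer for surface diffeomorphisms, and a conjecture of Berger holds for them in these regularities. The proof rests on a piecewise analytic map of the plane which is a renormalization of itself in many ways, and which corrects its own perturbations.
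\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction and statement of the main result}

For a smooth self-map $f$ of a compact manifold $M$, let $\Per^0_nf$ be the set of isolated fixed points of $f^n$. By Artin and Mazur \cite{AM65}, its cardinality is at most exponential in $n$ for a dense set of maps. In dimension one this set can be taken open and dense \cite{MMS92}. On surfaces the situation is different. Given a sequence $(a_n)_n$ of positive integers, say that $f$ has a \emph{fast growth} if
\begin{equation}\tag{$\star$}
\limsup_{n\to\infty}\frac{\Card \Per^0_nf}{a_n}\ge1 .
\end{equation}
Kaloshin \cite{Ka00} found open sets of $C^r$-diffeomorphisms, $2\le r<\infty$, in which $(\star)$ is topologically generic whatever the sequence. For $r=\infty$ see \cite{Tu15,Be21,AST21}.

A topologically generic set may be invisible from the point of view of measure. Kolmogorov and Arnold therefore tested properties along families. Let $B_k$ be the closed unit ball of $\R^k$. A family $(f_p)_{p\in B_k}$ is of class $C^r$ if it is $C^r$ jointly in the parameter and the point, and families are topologized accordingly.

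\begin{definition}
A property is \emph{typical} if, for every $k\ge1$, a topologically generic $k$-parameter family satisfies it at Lebesgue almost every parameter.
\end{definition}

\begin{problem}[Arnold {\cite[1992-13]{Ar04}}]\label{pb}
Is an exponential bound on the number of periodic points typical?
\end{problem}

For another notion of largeness, prevalence, Kaloshin and Hunt \cite{KH07} obtained a stretched exponential bound. Asaoka \cite{As17} showed by KAM theory that the area-preserving version of Problem \ref{pb} has a negative answer. Without a conservation law, the first negative answer is due to Berger \cite[Thm.~B]{Be21}. For $r<\infty$, he constructed an open set of $C^r$-families in which a generic one satisfies $(\star)$ at every parameter. His maps can be taken invertible when $\dim M\ge3$. He also proposed the following statement, where the open set consists of maps rather than of families.

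\begin{conj}[Berger \cite{Be21}]\label{conj}
For each $r\in\{1,\dots,\infty,\omega\}$, some nonempty open subset of $\Diff^r(M)$ has the following property. A generic family in it, with any number of parameters, has a fast growth at all small parameters.
\end{conj}

Very recently Berger \cite{Be26}, building on his work with Biebler \cite{BB26}, found an open set of $C^\infty$ self-maps of a surface in which generic families satisfy $(\star)$ at almost every parameter. These maps are again non-invertible. Indeed the constructions of \cite{Be21,BB26} use blenders \cite{BD96} and parablenders \cite{Be16}, for which a surface diffeomorphism leaves no room. For such diffeomorphisms, Mints and Turaev \cite{MT26} obtain persistent degenerate tangencies in a dense set of families. They do so on a ball of parameters which depends on the perturbation, and this does not give typicality.

We treat the case of surface diffeomorphisms, in class $C^\infty$ and at every parameter.

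\begin{theo}\label{theoA}
There is an integer $r_0$ such that every closed surface $M$ has a nonempty open set $U\subset\Diff^{r_0}(M)$ with the following property. Let $r_0\le r\le\infty$, let $k\ge0$ and let $(a_n)_n$ be a sequence of positive integers. Then a topologically generic $C^r$-family $(f_p)_{p\in B_k}$ of diffeomorphisms in $U$ satisfies, for every $p\in B_k$,
\[
\limsup_{n\to\infty}\frac1{a_n}\,\Card\{\text{hyperbolic sinks of $f_p$ of minimal period $n$}\}=\infty .
\]
In particular every $f_p$ satisfies $(\star)$.
\end{theo}

So for surface diffeomorphisms and $r_0\le r\le\infty$, Problem \ref{pb} has a negative answer and Conjecture \ref{conj} is true.

Here is the plan of the proof. We work with \emph{machines}, which are finite collections of product maps between rectangles. In Section \ref{s:flat} we realize them as return maps. We also recall that a very flat fixed point can be broken into as many sinks as we wish, as in \cite{Ka00,GST07}. The task is then to create such points over whole cubes of parameters.

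In Section \ref{s:semigroup} we consider finitely many interval maps, each applied with a small error. We show that the error of a word can be cancelled to high accuracy by appending a suitable word. In Section \ref{s:embed} we build a machine which executes arbitrary words. There is no third dimension in which to store a word, so we store it in the digits of the two coordinates, following Moore \cite{Mo91}. The orbit then runs through extremely thin rectangles, across which any perturbation is enormously amplified. The main point is to cancel this amplification. We run each part of the orbit five times forward and four times backward, in nine different projective coordinates. The net progress is one passage, while the errors add up to almost zero. In Section \ref{s:self} the machine simulates itself and corrects the remaining errors.

In Section \ref{s:proof} we obtain $U$ and deal with the parameters. If there are more functions of $p$ than monomials of degree $\le2s$, many of their linear combinations vanish to order $2s$. Renormalization can amplify these combinations at no cost. A $C^s$-small perturbation placed in them eventually outweighs the whole variation of the family. This replaces the parablender.

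The use of parameter jets and the colouring of parameter cubes by $2^k$ colours come from \cite{Be16,Be21}. Choosing a branch according to the perturbation is the covering principle of blenders \cite{BD96}. Two guiding ideas come from other fields: error correction by self-simulation, from G\'acs \cite{Ga01}, and averaging an error over several frames, from dynamical decoupling \cite{VKL99}. No result of these works is used in the proof.

Theorem \ref{theoA} does not settle all of Conjecture \ref{conj}. The integer $r_0$ is very large and we have not estimated it. The argument says nothing about small $r$ or about $r=\omega$. Also, when $M$ is orientable, the maps in $U$ reverse the orientation, and our cancellation needs this.

\section{From flat fixed points to fast growth of the number of periodic points}\label{s:flat}

\subsection{Machines}
Let $\beta=(1+\sqrt5)/2$. Let $\tau$ be the inverse of an even integer $\ge100$, to be fixed in Lemma \ref{masks}. Then $\A:=\tau\Z[\beta]$ is a dense subgroup of $\R$ which contains $1/2$ and satisfies $\beta\A=\A$.

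The \emph{elementary maps} are the multiplications by $\pm1,\,2^{\pm1},\,3^{\pm1},\,\beta^{\pm1}$ and, for $\alpha\in\A$, the time $\alpha$ maps of $\partial_x$, $x^2\partial_x$ and $x^3\partial_x$:
\[
x+\alpha,\qquad \frac{x}{1-\alpha x},\qquad \frac{x}{\sqrt{1-2\alpha x^2}} .
\]
Each is considered on the interval where the flow exists. A map of a segment is \emph{admissible} if it is a composition of elementary maps. Put $J=[-7,7]$.

\begin{definition}
A \emph{machine} $F$ consists of finitely many copies of the square $(2J)^2$, called \emph{sheets}, and finitely many \emph{pieces} $F_i$. A piece is a product of two admissible maps. It sends a closed rectangle $D_i\subset J^2$ of some sheet into the square $J^2$ of some sheet. In each sheet, the domains must have pairwise disjoint projections on one of the axes. The same is required of the images, possibly for the other axis.
\end{definition}

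A \emph{perturbation} is a collection $v=(v_i)_i$ of vector fields on the $D_i$. We write $F[v]$ for the collection of maps $F_i\circ(\id+v_i)$.

Let $D=\bigsqcup D_i$. For $\rho>0$ let $D^\rho=\bigsqcup D_i^\rho$, where $D_i^\rho$ is the open $\rho$-neighborhood of $D_i$ in $\C^2$ for the maximum norm. Put $D^0=D$. We attach to each machine a small $\varepsilon>0$ such that its pieces extend holomorphically beyond $D^{3\varepsilon}$. Finitely many other smallness conditions on $\varepsilon$, which depend only on the machine, appear in Section \ref{s:self}. Let $\cH$ be the Banach space of bounded holomorphic perturbations on $D^\varepsilon$, with the supremum norm $\|\cdot\|$. A holomorphic map is \emph{real} if it is real at real points.

\subsection{Machines carried by a diffeomorphism}

\begin{definition}
A diffeomorphism $f$ of $M$ \emph{carries} $F[v]$ if there are an embedding $\Lambda$ of the union of the sheets into $M$, called the \emph{chart}, and integers $n_i\ge1$ such that
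\[
f^{n_i}\circ\Lambda=\Lambda\circ F[v]\ \text{ on }D_i
\qand f^j(\Lambda(D_i))\cap\operatorname{im}\Lambda=\emptyset\ \text{ for }0<j<n_i .
\]
The orbit segments $(f^j(\Lambda(X)))_{0\le j\le n_i}$ with $X\in D_i$ are the \emph{returns}.
\end{definition}

The following is immediate from the definition.

\begin{fact}\label{post}
Let $\Psi$ be a diffeomorphism of the sheets with compact support in their interior. Extend $\Lambda\circ\Psi\circ\Lambda^{-1}$ to $M$ by the identity. If $f$ carries $F[v]$, then $\Lambda\circ\Psi\circ\Lambda^{-1}\circ f$ carries $\Psi\circ F[v]$, with the same chart.
\end{fact}

In particular we can change a small real $v\in\cH$ into another one $v'$. Indeed the images of the pieces are disjoint, so we may take for $\Psi$ a cut-off of $F[v']\circ F[v]^{-1}$. This $\Psi$ depends smoothly on $(v,v')$ and is the identity when $v'=v$.

\begin{lemma}\label{realize}
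Every machine $F$ is carried by a smooth diffeomorphism of $M$. Every $C^r$-close diffeomorphism carries some $F[v]$ with the same chart, and $v$ depends continuously on it in the $C^r$-topology. Among smooth families of such diffeomorphisms, those for which $(p,X)\mapsto v_p(X)$ is real analytic near $B_k\times D$ are $C^\infty$-dense.
\end{lemma}

\begin{proof}
Some diffeomorphism of $M$ preserves a disc $\Delta$ and reverses its orientation. Take a reflection if $M$ is orientable, and otherwise slide a disc along a one-sided curve. Identify $\Delta$ with a planar disc and embed the sheets in its interior by homotheties.

Write each orientation preserving piece as a composition of two orientation reversing maps, the first being affine onto a new rectangle of $\Delta$ outside the sheets. We now have finitely many orientation reversing analytic embeddings of rectangles, with disjoint domains and disjoint images. By the disc theorem \cite{Pa60}, two ordered collections of equally many disjoint embeddings of closed discs in the interior of $\Delta$, with the same orientations, differ by a compactly supported diffeomorphism. So our embeddings extend to a diffeomorphism of $M$, which carries $F$ with $n_i\le2$.

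The second assertion is clear. For the third, approximate the family near these rectangles by polynomials in the parameter and the point, and glue with a bump function.
\end{proof}

\subsection{Flat fixed points}
Let $\bF_*$ be the machine with one sheet and the single piece $(x,y)\in[-1,1]^2\mapsto(x,y/2)$. Let $v=(v^1,v^2)$ be a $C^1$-small perturbation. The points whose second coordinate is preserved by $\bF_*[v]$ form a graph $y=y_v(x)$. Put
\[
\Phi_v(x)=v^1(x,y_v(x)).
\]
We say that $v$ is \emph{$s$-flat} if the $s$-jet of $\Phi_v$ at $0$ vanishes.

\begin{lemma}\label{flat}
Let $s\ge1$. Let $(v_p)_p$ be a smooth family of $C^1$-small $s$-flat perturbations, defined on a neighborhood $O$ of a compact set $Q$ of parameters. For every $N$, there is a smooth family $(\Psi_p)_p$ as in Fact \ref{post} such that $\Psi_p\circ\bF_*[v_p]$ has at least $N$ hyperbolic attracting fixed points for each $p\in Q$. This family can be taken arbitrarily $C^s$-close to the identity, and equal to it for $p$ outside a compact subset of $O$.
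\end{lemma}

\begin{proof}
The function $(\id+\Phi_{v_p})^{-1}-\id$ is $x^{s+1}$ times a smooth function of $(p,x)$. Multiplied by a bump function of $x/\epsilon$, it has $C^s$-norm $O(\epsilon)$. Cut it off also in $y$ and $p$, and add it to the first coordinate. After composition with this diffeomorphism, $\bF_*[v_p]$ fixes pointwise the graph of $y_{v_p}$ over an interval independent of $p\in Q$.

Now compose with a cut-off of $(x,y)\mapsto(x-\epsilon'\sin(2\pi N'x),y)$, with $N'$ large and then $\epsilon'>0$ small. The points of the graph with $N'x\in\Z$ remain fixed. At them, the first row of the differential is multiplied by $t=1-2\pi N'\epsilon'$. Let $d\approx1/2$ be the lower right entry. As $1$ was an eigenvalue, the new eigenvalues $\lambda_1\approx1$ and $\lambda_2\approx1/2$ satisfy $(1-\lambda_1)(1-\lambda_2)=(1-t)(1-d)>0$. So these points are sinks.
\end{proof}

\section{Error correction in a semi-group of interval maps}\label{s:semigroup}

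We identify a vector field in one variable with a function, so that $\gamma^*V=(V\circ\gamma)/\gamma'$.

\subsection{Masks}
The next lemma gives two systems of coordinates, of cardinalities five and four, over each of which every affine vector field averages to zero.

\begin{lemma}\label{masks}
For a suitable $\tau$ there are admissible maps $\phi_0,\dots,\phi_8\colon J\to\operatorname{int}J$, called \emph{masks}, with the following properties. When $a$ runs over the even indices, or over the odd ones, the images $\phi_a(J)$ are pairwise disjoint and
\begin{equation}\label{moments}
\sum_a\frac1{\phi_a'}=0\qand\sum_a\frac{\phi_a}{\phi_a'}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $q\in\{4,5\}$. For $0\le j<q$ put $b_j=(-1)^j\binom{q-1}{j}$ and $\psi_j(t)=\alpha_j+\frac1{b_j(t-j)}$. Then
\[
\sum_j\frac1{\psi_j'}=-\sum_jb_j(t-j)^2,\qquad
\sum_j\frac{\psi_j}{\psi_j'}=-\sum_j\alpha_jb_j(t-j)^2-\sum_j(t-j).
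\]
The first sum is a finite difference of order at least $3$ of a quadratic polynomial, so it vanishes. The $(t-j)^2$ span the quadratic polynomials, so the second vanishes for some rational $\alpha_j$. We choose $\tau$ such that these rationals belong to $\A$, for both values of $q$.

The $\psi_j$ are distinct rational functions, so they take distinct values at some integer $t_0>5$. For $l$ large, take as masks the maps $\xi\mapsto\beta^{-l}\psi_j(t_0+\beta^{-l}\xi)$, with $q=5$ for the even indices and $q=4$ for the odd ones. They are admissible because $1/t=1-x/(1+x)$ with $x=t-1$.
\end{proof}

\subsection{Gates and noises}
Let $m\ge0$. A \emph{gate} is a letter of the following finite alphabet. Each gate acts as a map from $[-2,2]$ into $\operatorname{int}J$.
\begin{itemize}
\item The elementary multiplications, and the maps at times $\pm\tau,\pm\tau\beta$ of $\partial_x$, $x^2\partial_x$, $x^3\partial_x$.
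\item The \emph{references} $Z_j^\pm$ for $0\le j\le20$, and the \emph{channels} $S_1,\dots,S_m$. All of them act as the identity.
\end{itemize}
We also write $S_0=Z_0^+$.

\begin{fact}\label{words}
Fix $\alpha\in\A$. For $l\in\Z$, the time $\alpha\beta^l$ map of each of the three flows is a word of $O(\beta^{|l|})$ gates. Its partial times can be kept $2\tau$-close to the segment between $0$ and $\alpha\beta^l$.
\end{fact}

\begin{proof}
Multiplication by $\beta$ is an automorphism of the lattice $\Z[\beta]$ with eigenvalues $\beta$ and $-1/\beta$. So $\alpha\beta^l$ is a sum of $O(\beta^{|l|})$ terms $\pm\tau,\pm\tau\beta$. As long as terms of both signs are left, take a positive one if the partial sum is $\le0$ and a negative one otherwise. Afterwards the partial sums are monotone.
\end{proof}

Fix $\kappa\in(0,1)$ and let $\D_\kappa=\{|x|<\kappa\}\subset\C$. A \emph{noise} $c$ assigns to each gate $g$ a bounded holomorphic vector field $c_g$ on the $3\kappa$-neighborhood of $[-2,2]$. Its norm is $\|c\|=\max_g\sup|c_g|$. For a word $W=g_1\cdots g_n$, executed from left to right, put
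\[
c(W)=\sum_{j=1}^n(g_{j-1}\circ\dots\circ g_1)^*c_{g_j}.
\]
This is the first order error of $W$ when each $g$ is replaced by $g\circ(\id+c_g)$. A word is \emph{neutral} if its composition is the identity. From now on $\delta$ always denotes a negative power of $\beta$.

\subsection{Correction and amplification}

\begin{lemma}[Correction]\label{correct}
There is $\epsilon_*>0$ such that, for every $C_0$, there is $C$ with the following property. Let $c$ be a real noise with $\|c\|\le C_0$ and $|c_{Z_j^\pm}\mp x^j|\le\epsilon_*$ for all $j$. Let $\delta$ be small and $N\ge\delta^{-10}$. Let $V$ be a real holomorphic field on $\D_\kappa$ with $|V|\le N$. Then there is a neutral word $W$ of length at most $CN$, whose partial compositions are translations by less than $1$, such that
\[
|V+c(W)|\le C(\delta^{10}+N\delta^{21})\quad\text{on }\{|x|\le C_0\delta\}.
\]
\end{lemma}

\begin{proof}
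Let $(V_\nu)_\nu$ be the noises of the references. Put $\lambda=\tau\delta^{10}$ and $\tilde V_\nu=V_\nu(\cdot+\lambda)$. For $\epsilon_*$ and $\delta$ small:
\begin{enumerate}
\item[(a)] every real $20$-jet $Y$ at $0$ is the jet of some $\sum t_\nu V_\nu$ with $0\le t_\nu\le C|Y|$;
\item[(b)] every real $19$-jet $Y$ at $0$ is the jet of some $\sum t_\nu(\tilde V_\nu-V_\nu)$ with $|t_\nu|\le C|Y|/\lambda$.
\end{enumerate}
Indeed the $V_\nu$ are close to the monomials $\pm x^j$, and the $(\tilde V_\nu-V_\nu)/\lambda$ are close to their derivatives. So both statements hold with an error at most $|Y|/2$, and we iterate.

Let $N_1=\lceil C_1/\lambda\rceil$, with $C_1$ chosen below. The word $W$ translates by $\lambda$, repeats each reference $N_1+n_\nu$ times, translates by $-\lambda$, and repeats each reference $N_1-n_\nu+l_\nu$ times. Here $|n_\nu|\le N_1$ and $l_\nu\ge0$. The translations are given by Fact \ref{words}, so they contribute a field $V_T=O(1/\lambda)$. Thus
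\[
V+c(W)=\Big(V+V_T+N_1\sum_\nu(\tilde V_\nu+V_\nu)+\sum_\nu l_\nu V_\nu\Big)+\sum_\nu n_\nu(\tilde V_\nu-V_\nu).
\]
By (a) and rounding, there are integers $l_\nu=O(N+N_1)$ for which the $20$-jet of the parenthesis is bounded by a constant independent of $C_1$. By (b) and rounding, there are then integers $n_\nu=O(1/\lambda)$, again independently of $C_1$, for which the $19$-jet of the total is $O(\lambda)$. We choose $C_1$ so that $|n_\nu|\le N_1$.

The total is $O(N)$ on $\D_\kappa$, and its Taylor coefficient of degree $20$ is $O(1)$. So it is $O(\lambda+\delta^{20}+N\delta^{21})$ for $|x|\le C_0\delta$.
\end{proof}

\begin{lemma}[Amplification]\label{amplify}
Let $l\ge1$ and $\mu_0,\dots,\mu_m\in[-\beta^l,\beta^l]$. There is a neutral word $W$ of length $O(l)$, whose partial compositions are linear with slope in $[-1,1]$, such that for every noise $c$
\[
\Big|c(W)-\sum_{j=0}^m\mu_j\,c_{S_j}(0)\Big|\le C\,l\,\|c\|\quad\text{on }\D_\kappa .
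\]
The constants depend only on $m$ and $\kappa$.
\end{lemma}

\begin{proof}
The greedy algorithm writes $\max(\pm\mu_j,0)$ as $\sum_{i=0}^ld^\pm_{ij}\beta^i$ with $d^\pm_{ij}\in\{0,1\}$, up to an error less than $1$. Let $W^\pm$ divide $l$ times by $\beta$ and then multiply $l$ times by $\beta$. On the way down, after $i$ divisions, it applies the gates $S_j$ for which $d^\pm_{ij}=1$. Let $W$ consist of $W^+$, the gate $-1$, $W^-$ and the gate $-1$.

A gate $g$ applied at the point $\pm\beta^{-i}x$ contributes $\pm\beta^ic_g(0)+O(\|c\|)$. The main terms of the divisions and multiplications cancel between $W^+$ and $W^-$. Those of the $S_j$ give the announced sum.
\end{proof}

\section{Embedding the semi-group into a machine}\label{s:embed}

\subsection{Programs}
A \emph{state} $(e,\xi,\zeta)$ consists of a \emph{flag} $e\in\{0,1,2,3\}$ and two numbers, the \emph{registers}. There are two kinds of \emph{instructions}.
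\begin{itemize}
\item The first is given by a gate, a register and a flag $e$. It is executed when the flag is $e$, and applies the gate to the register.
\item The second, a \emph{test}, is given by a register and two flags $e\ne e'$. It is executed when the flag is $e$ or $e'$. The register must then belong to $\pm[\frac12,2]$, and $e,e'$ are exchanged if it is positive.
\end{itemize}
Under any other flag the instruction is skipped. A \emph{program} is a finite sequence of instructions.

Let $F'$ be a machine. Its data are denoted with primes. We translate its sheets along the diagonal of $\R^2$ by $0,100,200,\dots$, so that their projections on both axes are disjoint. Below, $\theta>0$ is a small constant which depends only on $m$.

\begin{definition}\label{simul}
A program \emph{simulates $F'$ at the scale $\delta$} if the following holds.
\begin{enumerate}
\item It starts with three multiplications by $1$ under the flag $0$, on $\xi$, $\zeta$ and $\xi$ in this order. Also $|\delta X|<\theta$ on the sheets of $F'$.
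\item It sends $(0,\delta X)$ to $(0,\delta F'_i(X))$ for $X\in D_i'$. The outcomes of the tests depend only on $i$.
\item Each successive content $\gamma$ of a register, which is a function of one coordinate of $X$, is holomorphic on the closure of $(D_i')^{3\varepsilon'}$. There $0<|\gamma'|<\theta$, and $\gamma$ is $\theta$-close to $[-\frac32,\frac32]$. When tested, it is $\theta$-close to $\pm1$.
\end{enumerate}
\end{definition}

\subsection{A machine which reads programs}
Consider the alphabet formed by the instructions and four more symbols: the blank $\bl$, the hole $\ast$, the delimiter $\S$ and the end marker $\#$. For each symbol $\mathsf a$ choose an admissible affine map $\pi_{\mathsf a}\colon J\to\operatorname{int}J$. We take them with disjoint images and a common slope $\mu\in(0,1)$. For a word $A=\mathsf a_1\cdots\mathsf a_n$ put $\pi_A=\pi_{\mathsf a_1}\circ\dots\circ\pi_{\mathsf a_n}$.

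The \emph{tape} of a program $\iota_1\cdots\iota_N$ with \emph{padding} $P$ is the word
\[
\#\ \bl^P\ \S\ \iota_1\cdots\iota_N\ \S\ \bl^P\ \# .
\]
A head stands between two symbols. Let $A$ be the word on its right, and $A'$ the word on its left, read backward. We encode them, together with the registers, by the point
\[
(x,y)=(\pi_A(\xi),\pi_{A'}(\zeta)).
\]
Moving the head to the right over $\mathsf a$ is the piece $\pi_{\mathsf a}^{-1}\times\pi_{\mathsf a}$ on $\pi_{\mathsf a}(J)\times J$. Moving it to the left is the inverse piece. Rewriting a symbol next to the head is also an affine piece.

We define a machine $G$. Its sheets are $\rew$, the four sheets $\run_e$, and two sheets $\out_{\iota,e}$ and $\back_{\iota,e}$ whenever the instruction $\iota$ is executed under the flag $e$. Its pieces are the following.
\begin{enumerate}
\item In $\run_e$ the head moves to the right over the instructions skipped under $e$. If it meets an executed instruction $\iota$, it replaces it by $\ast$ and goes to $\out_{\iota,e}$. The head is put on the right of the hole if $\iota$ concerns $\xi$, and on its left otherwise.
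\item Assume that $\iota$ concerns $\xi$. In $\out_{\iota,e}$ the head moves to the right over every symbol other than $\ast$ and $\#$. In $\back_{\iota,e}$ it moves to the left over the same symbols. In front of $\#$, the instruction is performed by the piece
\[
(\pi_\#(\xi),y)\in\out_{\iota,e}\longmapsto(\pi_\#(g(\xi)),y)\in\back_{\iota,e'},
\]
where $e'$ is the new flag. Such a piece is called an \emph{$x$-wall}. For a gate $g$ there is one wall, with $\xi\in[-2,2]$. For a test there is one for each sign of $\xi\in\pm[\frac12,2]$, with $g=\id$. If $\iota$ concerns $\zeta$, we exchange left and right and obtain \emph{$y$-walls}.
\item When the head meets the hole in $\back_{\iota,e}$, it restores $\iota$, stands on the right of it, and goes to $\run_e$.
\item When the head meets $\S$ in $\run_0$, it goes to $\rew$. There it moves to the left over instructions, and goes to $\run_0$ when it meets $\S$.
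\end{enumerate}
In each sheet the head has one direction of motion. The domains are distinguished by the symbol ahead of it and the images by the symbol behind it, together with the sign of the register in a test. Hence $G$ is a machine. It executes the program cyclically.

\subsection{Masking}
We now define a machine $G^x$. Each sheet $\mathsf s$ of $G$ is replaced by two sheets $(\mathsf s,\pm)$, and the pieces are the following.
\begin{itemize}
\item A piece of $G$ which is not an $x$-wall acts on the sheets $+$, and its inverse acts on the sheets $-$.
\item An $x$-wall is replaced by the \emph{crossing} $\pi_\#\phi_8(\xi)\mapsto\pi_\#\phi_0(g(\xi))$, between the sheets $+$.
\item If an $x$-wall starts from $\mathsf s$, we add the \emph{reflections} $\pi_\#\phi_a(\xi)\mapsto\pi_\#\phi_{a+1}(\xi)$, $\xi\in J$, from $(\mathsf s,+)$ to $(\mathsf s,-)$, for $a=0,2,4,6$. If an $x$-wall arrives in $\mathsf s$, we add the same maps from $(\mathsf s,-)$ to $(\mathsf s,+)$, for $a=1,3,5,7$.
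\end{itemize}
Crossings and reflections leave $y\in J$ unchanged. Masks of the same parity have disjoint images, so $G^x$ is a machine.

An orbit of $G$ lifts to $G^x$ as follows. Between two consecutive $x$-walls, $\xi$ is constant and has no influence on the motion. The lifted orbit runs through this stretch with $\phi_0(\xi)$ in place of $\xi$, then backward with $\phi_1(\xi)$, then forward with $\phi_2(\xi)$, and so on. It reaches the next wall with $\phi_8(\xi)$ and crosses it.

Thus every step of $G$ has nine \emph{lifts}. For an $x$-wall, these are the crossing and the four reflections on each of its sides. For any other step they are indexed by $a\in\{0,\dots,8\}$. Note that:
\begin{equation}\label{order}
\begin{gathered}
\text{the lifts of the steps preceding (resp.\ following) a wall}\\
\text{all come before (resp.\ after) its crossing.}
\end{gathered}
\end{equation}

Call $y$-walls of $G^x$ the copies of the $y$-walls of $G$ and their inverses. We repeat the construction with $y$ instead of $x$, and put
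\[
\bF_m:=(G^x)^y .
\]
Every step of $G$ now has $81$ lifts. They start at points
\begin{equation}\label{position}
(\pi_A\phi_a(\xi),\ \pi_{A'}\phi_b(\zeta))\quad\text{of a sheet with signs }((-1)^a,(-1)^b).
\end{equation}
The piece used by a lift depends on a mask which is not being changed only through its parity. This gives:

\begin{fact}\label{groups}
The lifts of a step of $G$ which is not an $x$-wall fall into $18$ groups. In each group the piece of $\bF_m$, the word $A$ and the coordinate $y$ are constant, while $a$ runs over all the indices of one parity. The symmetric statement holds for a step which is not a $y$-wall.
\end{fact}

\subsection{Renormalization}
Consider a tape whose program simulates $F'$. The \emph{cycle} of $X\in D'_i$ is the orbit segment of $G$ which starts with the wall of the first instruction, with registers $\delta X$. It stops just before this instruction is performed again.

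The starting point \eqref{position} of a lift $\nu$ of a step of the cycle is a holomorphic function $\Lambda_\nu(X)$, called a \emph{frame}. We fix $\theta$ so small that $\|D\Lambda_\nu\|\le1/3$, and that $\Lambda_\nu$ sends $(D_i')^{3\varepsilon'}$ into $D^{\varepsilon/3}$. Real points are sent into the interior of $D$. For a perturbation $v$ of $\bF_m$ put
\[
\cL v=\sum_\nu\Lambda_\nu^*v\quad\text{on }D_i',
\]
where the sum is over all the lifts of all the steps of the cycle.

\begin{proposition}\label{renorm}
The tape defines an operator $\cR$ on the $C^1$-small real perturbations of $\bF_m$. It extends holomorphically from a neighborhood of $0\in\cH$ to $\cH'$, with $\cR(0)=0$ and $D_0\cR=\cL$. If $f$ carries $\bF_m[v]$ and $v$ is $C^1$-small, then:
\begin{enumerate}
\item $f$ carries $F'[\cR(v)]$. The image of the new chart lies in that of the old one, and each new return is a concatenation of at least two old ones.
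\item Given a different tape, and provided $v$ is small enough for this pair of tapes, the new returns avoid the image of the chart given by the other tape.
\end{enumerate}
\end{proposition}

\begin{proof}
The orbit of $G^x$ passes nine times through the $y$-wall of the second instruction. Consider the crossing of $\bF_m$ which lifts the last of these passages. The position just after it will be called the \emph{section}, and denoted by $\Lambda(X)$.

Let $\cS$ be the set of lifts of the steps of the cycle which precede the section. Apply \eqref{order} to the two maskings. All lifts of earlier cycles precede the section, and all lifts of the steps beyond the wall of the third instruction follow it. So $\cS$ involves only the first three instructions and does not depend on $i$. Hence $\Lambda$ and
\[
Hv:=\sum_{\nu\in\cS}\Lambda_\nu^*v
\]
are defined on the whole sheets of $F'$. The orbit from $\Lambda(X)$ to $\Lambda(F'_i(X))$ consists of the lifts of the cycle which are not in $\cS$, and of the lifts in $\cS$ of the next cycle. Let $n$ be its length. Put $h=\id+Hv$ and define $\cR(v)$ on $D'_i$ by
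\begin{equation}\label{defR}
F'_i\circ(\id+\cR(v))=h^{-1}\circ\Lambda^{-1}\circ(\bF_m[v])^n\circ\Lambda\circ h .
\end{equation}
This is holomorphic in small $v\in\cH$, even with values in the bounded holomorphic maps on $(D')^{2\varepsilon'}$. To first order, the $n$ steps contribute $\cL v-Hv+(F'_i)^*Hv$. The conjugacy by $h$ contributes $Hv-(F'_i)^*Hv$. So $D_0\cR=\cL$.

Each of the words $A,A'$ ends with its only $\#$. Therefore two rectangles $\pi_A\phi_a(J)\times\pi_{A'}\phi_b(J)$ of the same sheet are disjoint unless their words and masks agree. The rectangle which contains the section determines the tape, the places of the hole and of the head, and the masks. So the orbit visits it only at sections, and the orbits of another tape never visit it. This persists for small $v$. We obtain (1) and (2), the new chart being the old one composed with $\Lambda\circ h$.
\end{proof}

\subsection{The derivative of the renormalization}
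The terms of $\cL v$ can be of order $\mu^{-2P}\|v\|$. Nevertheless their sum has a limit as $P\to\infty$, and this limit is the first order error studied in Section \ref{s:semigroup}.

\begin{lemma}\label{effective}
There is $\kappa>0$ with the following property. To each wall $\omega$ of $G$ is attached a real bounded linear map $v\in\cH\mapsto c_\omega(v)$. Its values are holomorphic fields on the $3\kappa$-neighborhood of $[-2,2]$, or of $\pm[\frac12,2]$ for a test. For every program which simulates a machine, $\cL$ converges in norm as $P\to\infty$ to
\[
\cL^\infty v=\sum\gamma^*c_\omega(v).
\]
The sum is over the walls $\omega$ met in the cycle, and $\gamma$ is the content of the relevant register just before $\omega$. Each term is a field in the corresponding coordinate of $X$.
\end{lemma}

\begin{proof}
We treat the first component; the second is symmetric. Let $V$ be bounded and holomorphic on the $\varepsilon$-neighborhood of $\pi_A(J)$. Then $V\circ\pi_A$ differs from an affine function by $O(\mu^{2|A|})\sup|V|$, while $\pi_A'=\mu^{|A|}$. By \eqref{moments}, when $a$ runs over one parity,
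\begin{equation}\label{cancel}
\Big|\sum_a(\pi_A\circ\phi_a)^*V\Big|\le C\mu^{|A|}\sup|V|
\end{equation}
on a fixed complex neighborhood of $J$. We take $\kappa$ so small that the gates send the $3\kappa$-neighborhood of $[-2,2]$ into it, and we assume $\theta<\kappa$.

By Fact \ref{groups}, a step which is not an $x$-wall contributes the pull-back by $\gamma$ of a field of size $O(\mu^{|A|})\|v\|$. The program being fixed, a cycle has $O(P)$ steps. So the steps with $|A|>P/2$ contribute $o(1)\|v\|$ in total.

The other steps are the $x$-walls and the moves over blanks just before and after them. For these $A=\bl^l\#$, and $A'$ starts with at least $P/2$ blanks. So $y$ is $O(\mu^{P/2})$-close to the fixed point $y_\bl$ of $\pi_\bl$. Replacing $y$ by $y_\bl$ costs $O(\mu^{P/2})\|v\|$. For the lifts of the wall this is clear, and for the moves we apply \eqref{cancel} to the difference.

After this replacement, the terms attached to a wall depend only on this wall and on the content of the register before it. They form a partial sum of a series in $l$, which converges geometrically by \eqref{cancel}. Its sum is $c_\omega(v)$.
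\end{proof}

For each register and each flag, the fields $c_\omega(v)$ of the corresponding gates form a noise in the sense of Section \ref{s:semigroup}.

Let $\iota$ be an instruction whose gate is a reference or a channel. Its \emph{main piece} is the crossing which starts from $(\out_{\iota,e},+,+)$. This piece is used exactly five times when $\iota$ is performed, and never otherwise. For a polynomial $Z$, let $\langle\iota,Z\rangle\in\cH$ be equal to $\frac15(\pi_\#\circ\phi_8)_*Z$ on the main piece, in the relevant coordinate, and to $0$ on the other pieces. For this perturbation, $c_\omega=Z$ at the wall of $\iota$ and $c_\omega=0$ at the other walls. Moreover $\cL\langle\iota,Z\rangle=\cL^\infty\langle\iota,Z\rangle$ for every padding.

Let $v^*_m$ be the sum of the $\langle\iota,\pm x^j\rangle$ over all instructions $\iota$ whose gate is a reference $Z^\pm_j$. In the following formulas, $S_j$ stands for the instruction with gate $S_j$, register $\xi$ and flag $1$:
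\[
\sS\colon u\in\C^m\mapsto\sum_{j=1}^mu_j\langle S_j,1\rangle,\qquad
\Pi v=\big(c_{S_j}(v)(0)\big)_{1\le j\le m},\qquad \Pi_0v=c_{S_0}(v)(0).
\]
Let $\cZ_m\subset\cH$ be the closed ball of center $v_m^*$ and radius $\epsilon_m$. We take $\epsilon_m$ so small that $|\Pi_0z|\ge1/2$ on $\cZ_m$, and that Lemma \ref{correct} applies to the noises of every real $z\in\cZ_m$. For such a $z$ put
\[
\Pi^zv=\Pi v-\frac{\Pi_0v}{\Pi_0z}\,\Pi z .
\]
The operators $\Pi^z$ are uniformly bounded, and
\begin{equation}\label{Pi}
\Pi^zz=0\qand\Pi^z\circ\sS=\id .
\end{equation}

\section{Self-simulation}\label{s:self}

The following proposition is the core of the proof. It says that one renormalization can restore the references and, at the same time, apply a very large matrix to the channels.

\begin{proposition}\label{key}
Let $m,m'\ge0$ and $R\ge1$. There is $C$ such that, for every small $\delta$, there is a finite set of tapes of $\bF_m$ which simulate $\bF_{m'}$ and have the following property. Let $z\in\cZ_m$ be real, and let $\bM$ be a real $m'\times m$ matrix with $\|\bM\|\le\delta^{-R}$. Then one of these tapes satisfies
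\[
\cL=\sS'\circ\bM\circ\Pi^z+\cK,\qquad\|\cK\|\le C\delta^{-19},\qquad\|\cK z-\delta v^*_{m'}\|\le C\delta^2 .
\]
This remains true if the paddings are increased.
\end{proposition}

By \eqref{Pi}, such a tape satisfies $\cL z=\cK z$.

\subsection{Simulation of an arbitrary machine}\label{ss:compile}
Let $F'$ be any machine, with its sheets placed in $\R^2$ as above. Fix a decomposition of its pieces into elementary maps.

\smallskip\noindent{\bf Step 1: an algorithm.}
A \emph{split} $e\to e'$ at a threshold $\alpha\in\A$ is performed when no point has the flag $e'$. It gives this flag to the points of flag $e$ for which a chosen coordinate is larger than $\alpha$. A \emph{merge} $e'\to e$ is the inverse operation.

We treat the pieces one after the other. The domains not yet treated have flag $0$, and the images already computed have flag $2$. For the piece $F'_i$, the definition of a machine provides a coordinate and $\alpha<\alpha'$ in $\A$ with the following property: the projection of $D_i'$ lies in $(\alpha,\alpha')$, and those of the other domains avoid $[\alpha,\alpha']$.
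\begin{itemize}
\item Split $0\to1$ at $\alpha$, split $1\to3$ at $\alpha'$, and merge $3\to0$ at $\alpha$. Now exactly $D_i'$ has flag $1$.
\item Apply under the flag $1$ the elementary maps which compose $F'_i$.
\item Choose in the same way a coordinate and $\alpha<\alpha'$ which isolate $F'_i(D_i')$ among the images. Split $2\to3$ at $\alpha$, merge $3\to1$ at $\alpha'$, and merge $1\to2$ at $\alpha$.
\end{itemize}
At the end, merge $2\to0$ at a threshold below all the sheets. This computes $F'$.

We take $\varepsilon'$ so small that the following holds on the closure of $(D')^{3\varepsilon'}$. All the flows used are defined at all intermediate times. Whenever a coordinate is compared with a threshold, their difference $t$ satisfies $\operatorname{Re}(t^2)>0$.

\smallskip\noindent{\bf Step 2: a program.}
We write the three initial instructions, and then the above algorithm conjugated by $X\mapsto\delta X$. At the same time we cut the instructions executed by each piece into \emph{blocks}. Each block has a \emph{mark}, which is a place in the program together with a flag. The points which have this flag at this place are exactly those which run through the block.

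\begin{itemize}
\item Each initial instruction is a block, marked after the third one.
\item A multiplication is a gate. The time $\alpha$ map of $x^j\partial_x$ becomes the time $\alpha\delta^{1-j}$ map, which we expand by Fact \ref{words}. For a translation the whole word, of length $O(1/\delta)$, is one block. In the other cases each gate is a block. These blocks are marked at their beginning.
\item For a split, we first translate the threshold to $0$, so that the register is $\delta t$. We apply the time $-\delta^{-4}/2$ map of $x^3\partial_x$, each gate being a block. We multiply by $\delta^{-2}$ and perform the test. Then, for each of the two flags, we translate by $\pm1$ toward $0$ and put a mark. After the mark we undo, in reverse order, all these operations except the test. For each flag, the instructions from the multiplications to the divisions form one block.
\item A merge is a split read backward, with inverse gates.
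\end{itemize}
Let us check the split. Along the cubic flow, the register and its derivative in $t$ are
\[
\delta t\,(1+Tt^2)^{-1/2}\qand\delta\,(1+Tt^2)^{-3/2},\qquad-\delta^2\le T\le\delta^{-2}+\delta^2 .
\]
As $\operatorname{Re}(t^2)>0$, the modulus of $1+Tt^2$ is comparable to $1+|T|$. At the test the register is $\pm(1+\delta^2t^{-2})^{-1/2}=\pm1+O(\delta^2)$, and its derivative is of order $\delta^2$. So the two sides of the threshold are brought far apart while each of them is contracted.

Hence the program simulates $F'$ when $\delta$ is small. Moreover, with $C$ independent of $\delta$:
\begin{enumerate}
\item[(B1)] There are at most $C\delta^{-4}$ blocks.
\item[(B2)] At a mark, the register $\gamma$ concerned satisfies $|\gamma|\le C\delta$ and $\delta^4/C\le|\gamma'|\le C\delta$.
\item[(B3)] The terms of $\cL^\infty v$ which come from a block add up to $\gamma^*V(v)$. Here $V(v)$ is a field on $\D_\kappa$ which does not depend on the piece, and $|V(v)|\le C\delta^{-2}\|v\|$.
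\end{enumerate}
For (B3), express the registers of the block in terms of the register $x$ at the mark. In a translation block they are $O(1/\delta)$ real translates of $x$. In a block with a test they are $O(1)$ translates of $x$, and the maps $\beta^{-l}(x\pm1)$ with $1\le\beta^l\le\delta^{-2}$, each taken at most twice.

\subsection{Proof of Proposition \ref{key}}
Apply the above to $F'=\bF_{m'}$. We decompose each main piece so that it passes through the coordinate $\xi=(\pi_\#\circ\phi_8)^{-1}(x)$. At that moment the register is $\gamma=\delta\xi$ and the flag is $1$. We add there an empty block. Note that $|\gamma'|$ is of order $\delta$ at its mark, and that
\begin{equation}\label{scaling}
\gamma^*(\delta^{1-j}x^j)=(\pi_\#\circ\phi_8)_*(\xi^j).
\end{equation}
Inserting a neutral word $W$ at a mark adds $\gamma^*c(W)$ to $\cL^\infty v$, where $c$ is the noise of $v$ for the register and the flag of the mark. The words of Lemmas \ref{correct} and \ref{amplify} preserve the conditions of Definition \ref{simul}. We make three kinds of insertions.

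\emph{Channels.} In the empty block of the main piece of $S_i$, $1\le i\le m'$, we insert the word of Lemma \ref{amplify}. Its coefficients are defined by
\[
\sum_{j=0}^m\mu_j\,c_{S_j}(v)(0)=\frac\delta5\,(\bM\,\Pi^zv)_i\quad\text{for all }v,
\]
so that $l=O(\log(1/\delta))$. By \eqref{scaling}, these constants contribute exactly $\sS'\bM\Pi^zv$ to $\cL^\infty v$. The rest of the error of the word is $O(\log(1/\delta))\|v\|$. We regard it as the field $V(v)$ of the block, so (B3) still holds.

\emph{References.} In the empty block of the main piece of a reference $Z_j^\pm$, we insert the word of Lemma \ref{correct} for the noise of $z$, with $V=\mp\frac15\delta^{2-j}x^j$ and $N=\delta^{-18}$. Its error is $-V+O(\delta^3)$. By \eqref{scaling}, these blocks contribute $\delta v^*_{m'}+O(\delta^2)$ to $\cL^\infty z$. Their contribution to the operator has norm $O(\delta^{-18}\cdot\delta^{-1})$.

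\emph{Corrections.} At the mark of every other block, including those of the channels, we insert the word of Lemma \ref{correct} for the noise of $z$, with $V=V(z)$ and $N=\delta^{-10}$. The error left in each block is $O(\delta^{10})$. By (B1) and (B2), the total contribution to $\cL^\infty z$ is $O(\delta^{-4}\cdot\delta^{-4}\cdot\delta^{10})=O(\delta^2)$. The contribution to the operator has norm $O(\delta^{-8}\cdot\delta^{-10})$.

This proves the proposition with $\cL^\infty$ instead of $\cL$. The length of the program is bounded in terms of $\delta$, so only finitely many programs occur. By Lemma \ref{effective}, all of them satisfy $\|\cL-\cL^\infty\|\le\delta^2$ for every large padding. \qed

\section{Proof of the main theorem}\label{s:proof}

\subsection{The open set}
Apply Proposition \ref{key} with $m=m'=0$ and a small $\delta_0$. We obtain a finite set $\mathcal T_0$ of tapes such that, for every real $z\in\cZ_0$, one of them satisfies
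\begin{equation}\label{restore}
\|\delta_0^{-1}\cL z-v_0^*\|\le\epsilon_0/2 .
\end{equation}
We need to apply them to perturbations which are small only in a $C^r$-norm. Let $|w|_{r,\rho}$ be the supremum on $D^\rho$ of the norms of the multilinear maps $D^jw$, $j\le r$. Put $|w|_r=|w|_{r,0}$. The next estimate expresses that the frames are contractions. It is proved in Appendix \ref{app}.

\begin{lemma}\label{Cr}
There is $A_0$, and for each $r\ge2$ there is $C_r$, such that the following holds for every tape of $\mathcal T_0$ and every $0\le\rho\le\varepsilon/2$. Let $z\in\cH$ be real, and let $w$ be real and analytic on $D^\rho$. If $\|z\|+|w|_{r,\rho}\le1/C_r$, then
\[
|\cR(z+w)-\cL z|_{r,2\rho}\le A_0\,2^{-r}|w|_{r,\rho}+C_r\big(|w|_{r-1,\rho}+\|z\|^2\big).
\]
If $\rho>0$, then $\cR$ is holomorphic near $z+w$, from the bounded holomorphic perturbations on $D^\rho$ to those on $D^{2\rho}$.
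\end{lemma}

We fix $r_0\ge2$ such that $A_02^{-r_0}\le\delta_0/8$.

\begin{proposition}\label{cascade}
For every small $\eta_0>0$, the perturbation $\eta_0v_0^*$ has a $C^{r_0}$-open neighborhood $\cV$ with the following property. For each real analytic $v\in\cV$ there is an infinite sequence of tapes of $\mathcal T_0$ along which the successive renormalizations are
\[
v_n=\eta_n(z_n+w_n),\qquad\eta_n=\eta_0\delta_0^n,\quad z_n\in\cZ_0\text{ real},\quad|w_n|_{r_0}\le1 .
\]
For large $n$ the $w_n$ belong to a bounded subset of $\cH$, and they tend to $0$ uniformly on $D^{\varepsilon/2}$.
\end{proposition}

\begin{proof}
Put $r=r_0$, $K=8C_r/\delta_0$ and $[w]=|w|_r+K|w|_{r-1}$. The constants $C$ below depend neither on $\eta_0$ nor on $v$.

Every real $C^r$-perturbation $g$ can be written
\begin{equation}\label{split}
g=Y+w\quad\text{with $Y$ a real polynomial on each $D_i$,}\quad\|Y\|\le C|g|_r,\quad[w]\le4|g|_r .
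\end{equation}
Indeed, assume $|g|_r=1$. On each rectangle, compose $g$ with a central homothety of ratio slightly less than $1$, and mollify. We get $\tilde g$ with $|\tilde g|_r\le1$, $|\tilde g-g|_{r-1}\le1/(2K)$ and $|\tilde g|_{r+1}\le C$. By the theorems of Ascoli and Weierstrass, $\tilde g$ is $1/(2K)$-close in $C^r$ to one of finitely many polynomials. This gives \eqref{split}.

Let $v=\eta(z+w)$, and choose the tape given by \eqref{restore}. By Lemma \ref{Cr},
\[
\cR(v)=\eta\delta_0\,(\delta_0^{-1}\cL z+g)\quad\text{with}\quad|g|_r\le\tfrac18[w]+C\eta .
\]
Write $g=Y+w'$ by \eqref{split}, and put $z'=\delta_0^{-1}\cL z+Y$. Then
\[
\|z'-v^*_0\|\le\epsilon_0/2+C([w]+\eta)\qand[w']\le\tfrac12[w]+C\eta .
\]
Take $\sigma>0$ small, then $\eta_0\ll\sigma$, and let $\cV=\{\eta_0(v_0^*+w):[w]<\sigma\}$. For $v\in\cV$ this step can be repeated forever, and $[w_n]\to0$.

It remains to enlarge the domain of analyticity. Fix $\rho_*=2^{-j}\varepsilon$ with $j\ge1$ and $C_r\rho_*\le\delta_0/8$. We have $|v_n|_{r-1,\rho}\le|v_n|_{r-1}+\rho|v_n|_{r,\rho}$. So Lemma \ref{Cr}, used with $z=0$, gives
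\[
|v_{n+1}|_{r,2\rho}\le\tfrac14\delta_0\,|v_n|_{r,\rho}+C\eta_n\quad\text{for }\rho\le\rho_* .
\]
As $v$ is analytic, $|v|_{r,\rho}\le C\eta_0$ for some $\rho>0$. By induction $|v_n|_{r,\rho_n}\le C\eta_n$, with $\rho_n=\min(2^n\rho,\rho_*)$. In particular the smallness assumption of the lemma holds at each step if $\eta_0$ is small. Once $\rho_n=\rho_*$, we apply the lemma $j$ more times and get $\|v_{n+j}\|\le C\eta_{n+j}$. So $(w_n)_n$ is eventually bounded in $\cH$. It tends to $0$ on $D$, hence on $D^{\varepsilon/2}$ by Montel's theorem.
\end{proof}

We take $\eta_0$ so small that Proposition \ref{renorm} applies to all the $v_n$, for all pairs of tapes of $\mathcal T_0$. Let $U$ be the set of diffeomorphisms near the one given by Lemma \ref{realize} for $\bF_0$, and whose perturbation belongs to $\cV$. It is $C^{r_0}$-open. It is nonempty for $\eta_0$ small, by Fact \ref{post}.

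\subsection{Flat fixed points which persist in a family}

\begin{proposition}\label{persist}
Let $k,s\ge1$. There are $m\ge1$, $\delta\in(0,1)$, $\bar\eta>0$ and $n_1$ with the following property. Let $0<\eta\le\bar\eta$, and let $t\mapsto v(t)$ be a real holomorphic map from the unit polydisc of $\C^k$ into $\eta\cZ_m$. For every $n\ge n_1$ there are $n+1$ tapes and a real holomorphic map
\[
u\colon\{|t|<\delta^{25n}\}\to\C^m\quad\text{with}\quad|u|\le\delta^{26sn}
\]
such that the following holds for real $t$. The first $n$ tapes simulate $\bF_m$ and the last one simulates $\bF_*$. Proposition \ref{renorm}(1) applies successively to the renormalizations of $v(t)+\sS u(t)$, and the last renormalization is $C^1$-small and $s$-flat.
\end{proposition}

\begin{proof}
Let $d=\binom{k+2s}{k}$ be the number of monomials in $t$ of degree $\le2s$, and put $m=s+104sd$.

\smallskip\noindent{\bf Step 1: the last tape.}
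The function $\chi(x)=(1+x^2)^{3/2}$ is not entire, so it satisfies no nontrivial linear differential equation with constant coefficients. As $\A$ is dense, there are $\alpha_0,\dots,\alpha_s\in\A$ such that the $s$-jets at $0$ of the $\chi(\cdot+\alpha_j)$ are independent. The map $\psi_j(x)=(x+\alpha_j)(1+(x+\alpha_j)^2)^{-1/2}$ is admissible, and $1/\psi_j'=\chi(\cdot+\alpha_j)$.

Decompose the first coordinate of $\bF_*$, which is the identity, as the product of the $\psi_j^{-1}\circ\psi_j$. Simulate $\bF_*$ as in \S\ref{ss:compile}, at a fixed scale $\delta_*$ and with a fixed padding. Given $I=\{i_0<\dots<i_s\}\subset\{1,\dots,m\}$, insert the channel $S_{i_j}$ after $\psi_j$. For the resulting tape,
\[
\cL\,\sS u=\Big(\delta_*^{-1}\sum_ju_{i_j}\,\chi(x+\alpha_j),\ 0\Big).
\]
Let $\cJ_I(v)$ be the $s$-jet at $0$ of $\Phi_{\cR(v)}$. The map $\cJ_I$ is holomorphic near $0\in\cH$ and vanishes at $0$. Its derivative there sends $v$ to the $s$-jet of the first component of $\cL v$ along $y=0$. So $D_0\cJ_I\circ\sS$ is the projection onto the coordinates in $I$, followed by an isomorphism.

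All this is done before $\delta$ is chosen. In Steps 2 and 3, the constants $C$ and $C_1$ do not depend on $\delta$.

\smallskip\noindent{\bf Step 2: the first $n$ tapes.}
Apply Proposition \ref{key} with $m'=m$, $R=26s$ and $\delta$ small. Put $L=\delta^{-26s}$ and $\eta_j=\eta\delta^j$. Starting from $v_0=v$, we construct real holomorphic maps $v_j$ from the unit polydisc into $\eta_j\cZ_m$.

Given $v_j$, let $z=v_j(0)/\eta_j$. Let $E\subset\R^m$ be spanned by the Taylor coefficients of degree $\le2s$ of $t\mapsto\Pi^zv_j(t)$. Then $\dim E\le d$. Let $\bM_j$ be the multiplication by $\delta^{-21}$ on $E$ and by $L$ on $E^\perp$. Take the tape associated with $(z,\bM_j)$, and put
\[
v_{j+1}(t)=\cR_j\big(v_j(\delta^{24}t)\big).
\]
The map $\Pi^zv_j$ vanishes at $0$ by \eqref{Pi}, and its component in $E^\perp$ is $O(|t|^{2s+1})$. By Cauchy's estimates,
\begin{gather*}
|\bM_j\Pi^zv_j(\delta^{24}t)|\le C\eta_j\big(\delta^{3}+L\delta^{24(2s+1)}\big)\le C\eta_j\delta^3,\\
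\|\cK_j(v_j(\delta^{24}t)-v_j(0))\|\le C\eta_j\delta^{5}.
\end{gather*}
Hence $\|v_{j+1}(t)-\eta_{j+1}v_m^*\|\le C\eta_j\delta^2+O(\eta_j^2)$, where the last constant depends on $\delta$. This is at most $\eta_{j+1}\epsilon_m$ if $\delta$ and then $\bar\eta$ are small.

\smallskip\noindent{\bf Step 3: the effect of the channels.}
Keeping these tapes, put
\[
v_0(t,u)=v(t)+\sS u\qand v_{j+1}(t,u)=\cR_j\big(v_j(\delta^{24}t,u)\big).
\]
There is a ball about $0\in\cH$ on which our finitely many tapes satisfy Proposition \ref{renorm}(1) and $\|D\cR-\cL\|\le1$. We take it so small that the $\cJ_I$ are bounded on it, and that the last tapes send it to $C^1$-small perturbations. On this ball each $\cR_j$ is $C_1L$-Lipschitz, with $C_1\ge1$. So if $\bar\eta$ is small, $v_0,\dots,v_n$ stay in this ball when
\[
|u|<\varrho_n:=c\,(C_1L)^{-n},
\]
where $c\in(0,1)$ depends on $\delta$ but not on $n$.

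We claim that $\partial_uv_j(0,0)=(\sS+\Gamma_j)N_j$, where $N_j$ is a real matrix and $\|\Gamma_j\|\le C\delta$. This holds for $j=0$ with $N_0=\id$ and $\Gamma_0=0$. At $v_j(0)$ we have $D\cR_j=\sS\bM_j\Pi^z+\tilde\cK$ with $\|\tilde\cK\|\le\delta^{-20}$. Put $T=\id+\Pi^z\Gamma_j$, so that $\|T-\id\|\le1/2$. By \eqref{Pi}, the claim holds at the rank $j+1$ with
\[
N_{j+1}=\bM_jTN_j\qand\Gamma_{j+1}=\tilde\cK\,(\sS+\Gamma_j)\,T^{-1}\bM_j^{-1},
\]
because $\|\bM_j^{-1}\|\le\delta^{21}$. Moreover we obtain
\[
\|N_n\|\le(2L)^n\qand|\det N_n|\ge(2^{-m}L^{m-d})^n .
\]
Let $\varsigma$ be the $(s+1)$-th largest singular value of $N_n$. Then $(2L)^{ns}\varsigma^{m-s}\ge|\det N_n|$. As $m\ge2s$ and $L^{d/(m-s)}=\delta^{-1/4}$, this gives
\[
\varsigma\ge(L\,\delta^{1/4}/8)^n .
\]
Let $W\subset\R^m$ be a subspace of dimension $s+1$ on which $|N_nu|\ge\varsigma|u|$. By the Cauchy--Binet formula, there is $I$ such that the projection of $N_nW$ onto the coordinates in $I$ has an inverse bounded in terms of $m$. At $v_n(0)$ we have
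\[
D\cJ_I\circ(\sS+\Gamma_n)=D_0\cJ_I\circ\sS+O(\delta+\bar\eta).
\]
By Step 1, the restriction of this map to $N_nW$ has an inverse of norm at most $C$, if $\delta$ and $\bar\eta$ are small.

\smallskip\noindent{\bf Step 4: solving the equation.}
For $t$ in the unit polydisc and $u'$ in the unit ball of $W\otimes\C$, put
\[
\Theta(t,u')=\cJ_I\big(v_n(t,\varrho_nu')\big).
\]
This map is real, holomorphic and bounded uniformly in $n$. By Step 2, $\Theta(t,0)=O(\delta^n)$. By Step 3, the derivative $\Theta_0=\partial_{u'}\Theta(0,0)$ satisfies
\[
\|\Theta_0^{-1}\|\le(C/c)\,(8C_1\delta^{-1/4})^n\le\delta^{-n/3}
\]
for $\delta$ small and $n$ large.

For $|t|,|u'|\le\delta^{n/2}$, the map $u'\mapsto u'-\Theta_0^{-1}\Theta(t,u')$ has derivative $O(\delta^{n/6})$, and its value at $0$ is $O(\delta^{2n/3})$. So for $n\ge n_1$ it is a contraction of the ball of radius $\delta^{n/2}$. Its fixed point $u'(t)$ is real holomorphic and solves $\Theta=0$. We put $u(t)=\varrho_n\,u'(\delta^{-24n}t)$. It is defined for $|t|<\delta^{25n}$, and $|u|\le L^{-n}$.
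\end{proof}

\subsection{Proof of Theorem \ref{theoA}}
Let $\mathcal G_N$ be the set of families in $U$ with the following property: for each $p\in B_k$ there is $q\ge N$ such that $f_p$ has at least $q\,a_q$ hyperbolic sinks of minimal period $q$. This set is $C^1$-open, because sinks persist and $B_k$ is compact. The families in $\bigcap_N\mathcal G_N$ satisfy the theorem. So it suffices to approximate a smooth family by one in $\mathcal G_N$ in the $C^s$-topology, for every $s\ge r_0$.

We may assume $k\ge1$, since a single map is a constant family. By Lemma \ref{realize}, we may assume that $f_p$ carries $\bF_0[v_p]$ with $v_p\in\cV$ jointly real analytic. Let $m,\delta,\bar\eta$ be given by Proposition \ref{persist}.

\smallskip\noindent{\bf Step 1: from $\bF_0$ to $\bF_m$.}
Apply Proposition \ref{key} to the simulation of $\bF_m$ by $\bF_0$, at a small scale $\delta_1$. For each real $z\in\cZ_0$, one of finitely many tapes satisfies $\|\delta_1^{-1}\cL z-v^*_m\|\le\epsilon_m/4$. We use these programs with $2^k$ different paddings, all larger than those of $\mathcal T_0$. We index the paddings by $(\Z/2\Z)^k$ and call them \emph{colours}.

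Let $p_1\in B_k$. Renormalize $v_{p_1}$ a large number $j$ of times as in Proposition \ref{cascade}, and then by the new tape associated with $z_j$, in any colour. The last operator $\cL$ involves only values on $D^{\varepsilon/3}$, so $\cL w_j\to0$. Hence for $j$ large the result lies in the interior of $\eta\cZ_m$, with $\eta=\delta_1\eta_j\le\bar\eta$. We also take $j$ so large that Proposition \ref{renorm}(2) applies at the last step to all pairs of old or new tapes.

We call this finite sequence of tapes an \emph{address}. By the last assertion of Lemma \ref{Cr}, the same address renormalizes $v_p$ for $p$ in a complex neighborhood of $p_1$. The result $\hat v_p\in\eta\cZ_m$ is holomorphic in $p$. By compactness, we obtain $\ell_0>0$ and finitely many addresses with the following property. For each $p_0\in B_k$ and each colour, some address of this colour is valid in this sense on the polydisc of center $p_0$ and radius $\ell_0$.

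Suppose that two addresses of different colours are valid at the same real $p$. Neither is a prefix of the other, because only the last tape of an address lies outside $\mathcal T_0$. Apply Proposition \ref{renorm}(2) at the first place where they differ, and Proposition \ref{renorm}(1) afterwards. We get:
\begin{equation}\label{indep}
\text{the returns of one address avoid the image of the chart of the other.}
\end{equation}

\smallskip\noindent{\bf Step 2: creating flat fixed points.}
Let $n$ be large and $\ell=\ell_0\delta^{25n}/10$. Tile $\R^k$ by closed cubes $Q$ of side $\ell$, coloured by their position modulo $2$. The concentric open cubes $2Q$ of a given colour are pairwise disjoint.

For each $Q$ which meets $B_k$, choose $p_Q\in Q\cap B_k$, and an address of the colour of $Q$ valid around $p_Q$. Apply Proposition \ref{persist} to $t\mapsto\hat v_{p_Q+\ell_0t}$. Let $u_Q(p)$ be the product of $u((p-p_Q)/\ell_0)$ with a bump function of scale $\ell$, equal to $1$ on $\frac32Q$ and supported in $2Q$. By Cauchy's estimates,
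\[
\|u_Q\|_{C^s}=O(\delta^{26sn}\ell^{-s})=O(\delta^{sn}).
\]
Using Fact \ref{post}, we change $\hat v_p$ into $\hat v_p+\sS u_Q(p)$. At a given parameter at most one cube of each colour is involved. By \eqref{indep}, the corresponding changes have disjoint supports, and none of them alters the returns of another. They are made in finitely many smooth families of charts which do not depend on $n$. So the total perturbation of $(f_p)_p$ is $O(\delta^{sn})$ in the $C^s$-topology.

\smallskip\noindent{\bf Step 3: conclusion.}
For $p\in\frac32Q\cap B_k$, the new diffeomorphism carries an $s$-flat perturbation of $\bF_*$, with a chart which is smooth in $p$. By Proposition \ref{renorm}(1), its return time $q$ is at least $2^n\ge N$. It depends only on $Q$.

Now $n$ is fixed. For each $Q$, Lemma \ref{flat} and Fact \ref{post} give an arbitrarily $C^s$-small perturbation, supported over $\frac32Q$. It creates at least $q\,a_q$ hyperbolic attracting fixed points of the return map for every $p\in Q\cap B_k$. By \eqref{indep} again, these perturbations do not interfere. As $q$ is a first return time, the new points are sinks of minimal period $q$. So the perturbed family belongs to $\mathcal G_N$. \qed

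\appendix
\section{Proof of Lemma \ref{Cr}}\label{app}

On $D^{2\varepsilon}$ we have $\cR(z)-\cL z=O(\|z\|^2)$. By Cauchy's estimates the same holds for $|\cdot|_{r,\varepsilon}$. It remains to compare $\cR(z+w)$ with $\cR(z)$.

Formula \eqref{defR} computes $\id+\cR(v)$ on $D_i^{2\rho}$ from the identity, through a fixed finite sequence of operations on a map $Y$. There are three kinds:
\begin{enumerate}
\item composition on the left with a fixed holomorphic map;
\item $Y\mapsto Y+\sum_\nu(a_\nu\circ Y)\cdot(v\circ b_\nu\circ Y)$, with fixed holomorphic $a_\nu$ and $b_\nu$; this covers $\id+v$ and $h$;
\item the inverse of such an operation, for $h^{-1}$.
\end{enumerate}
When $v=0$, each $b_\nu\circ Y$ is a frame, so its derivative has norm at most $1/3$. Suppose that $Y$ is real and $C^1$-close to its value for $v=0$. Then $b_\nu\circ Y$ is $\frac25$-Lipschitz and sends $D_i$ into $D$. So it sends $D_i^{2\rho}$ into $D^{4\rho/5}$.

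Hence, for $v$ real with $|v|_{1,\rho}$ small, all the operations are well defined and preserve these properties of $Y$. For the third kind we use the contraction principle. When $\rho>0$, only the values of $v$ on a compact subset of $D^\rho$ are involved. This gives the last assertion of the lemma.

By the Fa\`a di Bruno formula, $D^r(w\circ b_\nu\circ Y)$ is the sum of $D^rw\cdot(D(b_\nu\circ Y))^{\otimes r}$ and of terms which are linear in the lower derivatives of $w$. The first term has norm at most $2^{-r}|w|_{r,\rho}$. By induction the maps $Y$ have bounded $C^r$-norms, so the other terms are at most $C_r|w|_{r-1,\rho}$.

Let $\Delta$ and $\Delta'$ be the differences between the maps $Y$ computed for $z+w$ and for $z$, before and after one operation. The coefficient of $D^r\Delta$ in $D^r\Delta'$ involves only first derivatives. So, with $A_1$ independent of $r$,
\begin{align*}
|\Delta'|_{r-1,2\rho}&\le C_r\big(|\Delta|_{r-1,2\rho}+|w|_{r-1,\rho}\big),\\
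|\Delta'|_{r,2\rho}&\le A_1\big(|\Delta|_{r,2\rho}+2^{-r}|w|_{r,\rho}\big)+C_r\big(|\Delta|_{r-1,2\rho}+|w|_{r-1,\rho}\big).
\end{align*}
For the third kind, the norm of $\Delta'$ also appears on the right, with a factor $C_r\|z\|$, and it is absorbed. The number of operations does not depend on $r$. Iterating these two inequalities proves the lemma. \qed

\end{document}
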